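\documentclass{amsart}
\usepackage{amscd,amssymb}
\usepackage{fullpage}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\oCC}{\overline{\mathcal{C}}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qq}{\mathbb{Q}_q}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\hS}{\widehat{S}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\Gm}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\Sg}{\Sigma}
\newcommand{\Lm}{\Lambda}
\newcommand{\ot}{\otimes}
\newcommand{\tm}{\times}
\newcommand{\xra}{\xrightarrow}
\newcommand{\un}{\underline}
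\newcommand{\psb}[1]{[\![#1]\!]}
\newcommand{\mxi}{\mathfrak{m}}
\newcommand{\nxi}{\mathfrak{n}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pic}{\operatorname{pic}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Tot}{\operatorname{Tot}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The growth of the exotic Picard groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

In~\cite{hms} Hopkins, Mahowald and Sadofsky compare the Picard group
of the $K(n)$-local category with the group of invertible Morava
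modules.  The algebraic group has now been computed at all heights and
primes~\cite{bssw:pic}, but little is known about the kernel $\kappa_n$
of the comparison, which is called the exotic Picard group.  In
particular, it seems to have been open whether, at a fixed odd prime,
the rank or the exponent of $\kappa_n$ can be bounded independently of
$n$.  We show that neither can: the exponent grows at least
exponentially with $n$, and the rank grows faster than any polynomial.
A key step has a parallel in Strickland's proof of Gross--Hopkins
duality~\cite{st}.

We begin by recalling what is known.  Let $\CK$ be the category of
$K(n)$-local spectra at a prime $p$, with unit $\hS$.  Put $q=p^n$ and
$W=W(\Fq)$, and let $E$ be Morava $E$-theory, with
$E_0=W\psb{u_1,\ldots,u_{n-1}}$.  Its automorphism group is
$\Gm=D^\tm\rtimes\Gal(\Fq/\Fp)$, where $D$ is the maximal order in the
division algebra of invariant $1/n$ over $\Qp$.  An invertible spectrum
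$X\in\CK$ lies in $\kappa_n$ if its completed $E$-homology is isomorphic
to $E_*$, compatibly with $\Gm$.  The group $\kappa_n$ is an abelian
$p$-group of finite exponent (see~\cite[Section 2]{bssw:pic}), and it
vanishes if $2p-1>n^2$ and $p-1\nmid n$~\cite{hms}.  For $p=2$ it is
always nonzero~\cite{hls}, and $\kappa_2$ has order $2^9$~\cite{bbghps}.
For odd $p$, the exotic spectra that we know of in the literature all
have height $p-1$.  One has $\kappa_2=(\Z/3)^2$ at $p=3$~\cite{ghmr};
for larger primes there are nonzero elements in~\cite{bghs} and upper
bounds in~\cite{blllsz}.  From now on $p$ is odd.

\begin{theorem}\label{thm-main}\leavevmode
 \begin{itemize}
  \item[(a)] If $k,r\geq 1$ and $n+1\geq k(2r+1)(p-1)$, then $\kappa_n$
   has a subgroup isomorphic to $(\Z/p^r)^k$.  Thus any finite abelian
   $p$-group embeds in $\kappa_n$ for all sufficiently large $n$.
  \item[(b)] For any $d$, the group $\kappa_n$ has an elementary abelian
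   subgroup of rank at least $n^d$ for all sufficiently large $n$.
 \end{itemize}
\end{theorem}

We deduce this from a statement saying that $\kappa_n$ sees the
$J$-groups of finite groups through a range that grows with $n$.  Let
$KU$ denote $p$-complete $K$-theory.  Fix a topological generator $g$ of
$\Zp^\tm$, and let $\psi$ be the corresponding Adams operation.  If
$f\in\Z[\lambda_1,\ldots,\lambda_n]$ and $U$ is a representation or
vector bundle of rank $n$, we write $f(U)$ for the class obtained by
substituting $[\Lm^aU]$ for $\lambda_a$.  Let $I$ be the ideal of
polynomials $f$ for which $f(U)$ has virtual rank zero.

\begin{theorem}\label{thm-detect}
 There is a homomorphism $f\mapsto X_f$ from $I$ to $\kappa_n$ with the
 following property.  Let $G$ be a finite subgroup of $GL_m(\Z)$, where
 $0<m<n$, and let $U$ be the representation $\Q^{n-m}\oplus\Q^m$, with
 trivial action on the first summand.  Let $Y$ be a finite complex of
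 dimension at most $n-m+1$ with a map to $BG$.  If $X_f\simeq\hS$, then
 the image of $f(U)$ in $KU^0Y$ lies in $(\psi-1)KU^0Y$.
\end{theorem}

The spectra $X_f$ are obtained by applying the $J$-homomorphism to the
standard $n$-dimensional representation of $\Gm$ and its exterior
powers.  The difficulty is to prove that they are nontrivial, as $G$ need
not be a subgroup of $\Gm$; indeed, $\Gm$ may have no $p$-torsion.

Strickland shows that the dual of $E$ is $\Sg^{-n^2}E$ by combining
descent along $\hS\to E$ with the fact that a compact $p$-adic analytic
group, acting on its completed group ring, has cohomology only in the top
degree~\cite[Propositions~5 and~16]{st}.  A very large module can thus be
invisible in low degrees.  We use the same two ingredients, but apply the
second to a lattice of translations of Drinfeld's symmetric space.  This
makes most of the cohomology of that space disappear through a range of
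degrees, and allows us to compare $BG$ with $B\Gm$.

Drinfeld's space was brought into chromatic homotopy theory by Barthel,
Schlank, Stapleton and Weinstein~\cite{bssw:rat,bssw:pic}.  The work
closest in method to ours is theirs with Mann, Ray, Senger and Zhou on
chromatic splitting in coheight one~\cite{bmr}.  They map $E$ to the
Lubin--Tate theory of a perfectoid field, and they meet the same degree
shift in the form of their Heyer--Jacquet module.  The use of a
$J$-homomorphism to construct invertible spectra goes back
to~\cite{bghs,bbghps}.  Some further comparisons are made in
Remark~\ref{rem-comparison}.

We now turn to the proofs, starting with some notation.  We work with
$\infty$-categories, and take the spectra $S$, $ku$ and
$bu=\tau_{\geq 2}ku$ to be $p$-complete.  We put $J=L_{K(1)}S$, so there
is a cofibration
\[ J\to KU\xra{\psi-1}KU\xra{\partial}\Sg J. \]
For a perfect $\Fp$-algebra $B$, let $S_B$ be the ring of spherical Witt
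vectors.  It is the $p$-completion of a wedge of spheres, with
$\pi_0S_B=W(B)$.  For any $p$-complete $E_\infty$ ring $A$, the space of
$E_\infty$ maps $S_B\to A$ is the discrete set
$\Hom(B,\pi_0A/p)$~\cite[Example 5.2.7]{lu}.  For a spectrum $M$, we
write $M_B$ for the $p$-completion of $M\wedge S_B$.  If $Z=\lim Z_i$ is a
profinite set, we put $M^Z=M_{C(Z,\Fp)}$; this is the completed colimit
of the spectra $M^{Z_i}$.

Let $\CT$ be the category of $\Gm$-torsors $\widetilde{Z}\to Z$ over
profinite sets, and put $M^{B\Gm}=\lim_{\CT}M^Z$.  All such torsors are
trivial, so $M^{B\Gm}=\Tot M^{\Gm^\bullet}$, where $\Gm^\bullet$ is the
nerve of $\Gm$.  (Here and below we impose a suitable bound on
cardinalities when taking limits.)

We say that a perfectoid space $T$ is \emph{split} if it is strictly
totally disconnected in the sense of~\cite[Section 7]{sc}.  Such a space
is affinoid and all its \'etale covers have sections.  The set $\pi_0T$
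is profinite, and each component has the form $\Spa(L,L^+)$ with $L$
algebraically closed.  An example is $Z\tm\Spa\Cp$.  We write
$\OO^\flat(T)$ for the tilt of $\OO(T)$.

\begin{lemma}\label{lem-rigid}
 For split spaces $T$ over $\Cp$ there is a natural multiplicative
 equivalence between $ku^{\pi_0T}$ and the $p$-completed connective
 algebraic $K$-theory of $\OO(T)$.
\end{lemma}
\begin{proof}
 By Suslin's theorems~\cite{su1,su2}, extensions of algebraically closed
 fields of characteristic zero induce equivalences on $p$-completed
 $K$-theory, and the common value is $ku$.  Finite partitions of $\pi_0T$
 therefore give a map $ku^{\pi_0T}\to K(\OO(T))^\wedge_p$.  This comes from
 a map of sheaves on $\pi_0T$, so we need only examine its stalks modulo
 $p$.  Let $A$ and $A^+$ be the colimits of $\OO$ and $\OO^+$ over the open
 and closed neighbourhoods of a component $\Spa(L,L^+)$.  Then $A^+$ is
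 henselian along $p$, and it maps onto $L^+$ with kernel
 $\bigcap_ip^iA^+$.  This is also the kernel of $A\to L$, so $A$ is
 henselian along it.  Gabber's rigidity theorem~\cite{ga} now gives
 $K(A)/p=K(L)/p=ku/p$.
\end{proof}

It follows that a continuous representation of $\Gm$ over $\Cp$ has a
class in $\pi_0ku^{B\Gm}$, since it gives a projective module over
$C(Z,\Cp)$ for each torsor over $Z$.  Similarly, a representation of a
discrete group $P$ has a class in $ku^0BP$.  For a rational representation
of a finite group this is the usual class.

Let $E^j$ be the $K(n)$-local smash product of $j+1$ copies of $E$.  These
form a cosimplicial $E_\infty$ ring, with
$\pi_0E^\bullet=C(\Gm^\bullet,E_0)$~\cite[Theorem 12 and Lemma 14]{st}.  The
inclusion of $C(\Gm^\bullet,\Fp)$ in $\pi_0E^\bullet/p$ gives a map
$S^{\Gm^\bullet}\to E^\bullet$.  By descent~\cite[Proposition 10.10]{ma} we
have $\Pic(\CK)=\pi_0\Tot\pic(E^\bullet)$, where $\pic$ denotes the Picard
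spectrum of the category of $K(n)$-local modules.

\begin{definition}\label{def-X}
 Choose an isomorphism $\Cp\ot_{\Zp}D\simeq M_n(\Cp)$, and let $V$ be the
 resulting $n$-dimensional representation of $D^\tm$.  The Frobenius
 element of $\Gm$ acts on $D$ as conjugation by an element $\Pi$ with
 $\Pi^n=p$, so we can extend $V$ to $\Gm$ by letting it act as
 $p^{-1/n}\Pi$.  For $f\in I$, the class $f(V)$ has rank zero, so it lifts
 uniquely to a class $\xi_f\in\pi_0bu^{B\Gm}$.

 The complex $J$-homomorphism is a map $j\colon bu\to\Sg\tau_{\geq 1}gl_1S$.
 Passing to completed colimits from the case of finite sets, we obtain
 natural maps $bu^Z\to\Sg\tau_{\geq 1}gl_1(S^Z)$.  We let $X_f$ be the image
 of $\xi_f$ under the composite
 \[ bu^{B\Gm}\to\Tot\Sg gl_1(S^{\Gm^\bullet})\to\Tot\Sg gl_1(E^\bullet)
    \to\Tot\pic(E^\bullet). \]
\end{definition}

\begin{lemma}\label{lem-exotic}
 The rule $f\mapsto X_f$ gives a homomorphism $I\to\kappa_n$.  If
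 $X_f\simeq\hS$, then $\xi_f$ already maps to zero in
 $\pi_0\Tot\Sg gl_1(E^\bullet)$.
\end{lemma}
\begin{proof}
 Additivity is clear.  The Morava module of $X_f$ is $E_*$, twisted by the
 cocycle that the descent datum determines in
 $\pi_1\pic(E^1)=C(\Gm,E_0^\tm)$.  Our composite factors through
 $\Tot\tau_{\geq 2}\pic(E^\bullet)$, so this cocycle is trivial.  For the last
 claim, the cofibre of $\Sg gl_1(E^j)\to\pic(E^j)$ is concentrated in
 degree zero, so its totalisation has $\pi_1=0$.
\end{proof}

To make the problem additive we use the logarithm
$\ell\colon gl_1A\to L_{K(1)}A$, which is natural in the $E_\infty$ ring
$A$~\cite{re}.  It is the $K(1)$-localisation map of $gl_1A$, followed by
the equivalence $L_{K(1)}gl_1A\simeq L_{K(1)}A$ that comes from the
Bousfield--Kuhn functor.  The next fact is known (compare~\cite{cl}).

\begin{lemma}\label{lem-log}
 The composite $\ell j\colon bu\to\Sg J$ is a unit multiple of the
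 restriction of $\partial$.
\end{lemma}
\begin{proof}
 We have $[bu,\Sg J]=[KU,\Sg J]=\Zp$, by the case $n=1$
 of~\cite[Proposition 16]{st}.  Any map that is nonzero on
 $\pi_{2p-2}$ is a generator, because $\pi_{2p-3}J=\Z/p$.  This applies to
 $\partial$.  As $\alpha_1$ lies in the image of $j$, it remains to see
 that $\ell(\alpha_1)\neq 0$.  Now $\alpha_1$ extends over the mod $p$ Moore
 space with top cell in dimension $2p-2$, and this space has an Adams
 self-map~\cite{cn}.  On maps from such a space, $K(1)$-localisation is given
 by inverting the self-map, and so depends only on the underlying pointed
 space of the target~\cite{bo}.  The identity components of
 $\Om^\infty gl_1S$ and $\Om^\infty S$ agree, so $\ell(\alpha_1)$ is the
 ordinary image of $\alpha_1$ in $\pi_*J$, which is nonzero.
\end{proof}

We next need a way to map $E^\bullet$ to $K(1)$-local rings.  This comes from
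Lurie's deformation theory; a more general theory of the same kind is
developed in~\cite{bmr}.  Let $\GG_0$ be the $p$-divisible group of the
Honda formal group over $\Fq$, and let $\GG$ be its universal deformation
over $E_0$.

\begin{definition}
 An \emph{oriented pair} is a $p$-complete $E_\infty$ ring $A$ for which
 $\pi_0A/p$ is reduced, together with a $p$-divisible group over $A$ and an
 orientation of its identity component~\cite{lu}.  Its \emph{reduction} is
 the ring $\pi_0A/p$ with the induced $p$-divisible group.  A map of pairs
 (of either kind) is a ring map together with an identification of the
 second group with the base change of the first.
\end{definition}

A $K(n)$-local complex periodic $E_\infty$ ring carries a natural oriented
$p$-divisible group, the Quillen $p$-divisible
group~\cite[Section 4.6]{lu}.  This makes $E^\bullet$ a cosimplicial oriented
pair.  Its reduction is $(C(\Gm^\bullet,E_0/p),\GG)$, with the cosimplicial
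structure given by the action of $\Gm$ on $(E_0,\GG)$.

\begin{proposition}\label{prop-lift}
 For any oriented pair $A$, the space of maps of oriented pairs
 $E^j\to A$ is equivalent to the set of maps between the reductions.
\end{proposition}
\begin{proof}
 The ring $E_0/p$ is Noetherian and $F$-finite, and $\GG$ is nonstationary
 over it, because the Kodaira--Spencer map is an isomorphism.
 By~\cite[Theorems 3.1.15 and 3.4.1]{lu}, the pair $(E_0/p,\GG)$ has a
 spectral deformation ring $R$.  This is a connective Noetherian $E_\infty$
 ring, complete along the kernel of a surjection $\pi_0R\to E_0/p$, and
 continuous maps from $R$ to complete adic $E_\infty$ rings classify
 deformations of the pair.

 Let $R'$ be the spectral deformation ring of $(\Fq,\GG_0)$, so that
 $\pi_0R'=E_0$.  The ring $R$ is also complete along its maximal ideal, so
 its $p$-divisible group is classified by a map $R'\to R$.  The composite
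 $E_0\to\pi_0R\to E_0/p$ classifies $\GG$, so it is the quotient map.  In
 the other direction, $R'$ with the $p$-adic topology carries a deformation
 of $(E_0/p,\GG)$, giving a map $R\to R'$.  The two universal properties
 show that these maps are mutually inverse.  Thus $R$ is just $R'$ with the
 $p$-adic topology.  Moreover, $E$ is the $R'$-algebra that classifies
 orientations of the identity component~\cite[Section 6]{lu}.

 As $\pi_0A/p$ is reduced, $(p)$ is the largest ideal of definition for the
 $p$-adic topology on $A$.  We conclude that a ring map $E\to A$ amounts to
 an oriented $p$-divisible group over $A$ together with a map from
 $(E_0/p,\GG)$ to its reduction.  This proves the case $j=0$.

 In general, the ring $\pi_0E^j/p=C(\Gm^j,\Fq)\psb{u_1,\ldots,u_{n-1}}$ is
 flat and relatively perfect over $E_0/p$.  By~\cite[Theorem 5.2.5]{lu} it
 lifts to a connective $p$-complete $\tau_{\geq 0}E$-algebra, and maps from
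 this lift to any other such algebra are the same as $E_0/p$-algebra maps
 on $\pi_0/p$.  The resulting map from the lift to $\tau_{\geq 0}E^j$ is an
 equivalence, as we see by tensoring down to $E_0/p$.  Thus $E$-algebra maps
 $E^j\to A$ are the same as $E_0/p$-algebra maps $\pi_0E^j/p\to\pi_0A/p$,
 and the claim follows from the case $j=0$.
\end{proof}

Our targets will be as follows.  Let $B$ be perfect, and let $\HH$ be a
$p$-divisible group over $B$ that is \emph{ordinary}, by which we mean an
extension of an \'etale group by a connected group of height one.  The
extension splits uniquely.  By~\cite[Theorem 5.0.2]{lu} there is a
functorial $K(1)$-local even periodic $E_\infty$ ring $\CE(B,\HH)$, with
$\pi_0=W(B)$, whose Quillen $p$-divisible group lifts the connected part.
Adding on the unique lift of the \'etale part, we obtain an oriented pair
with reduction $(B,\HH)$.  If the connected part is $\mu_{p^\infty}$ then
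$\CE(B,\HH)=KU_B$, and multiplication by $g$ on $\HH$ induces
$\psi^{\pm 1}$.

We now recall some facts about the Lubin--Tate tower; see~\cite[Sections 6
and 7]{sw} and~\cite{bssw:rat}.  Put $\Qq=W[1/p]$, and let $\CM$ be the
Lubin--Tate space of infinite level over $\Qq$.  A map to $\CM$ from an
affinoid perfectoid space $T$ over $\Qq$ consists of a continuous
$W$-algebra map $E_0\to\OO^+(T)$ and a basis $e_1,\ldots,e_n$ for the Tate
module of $\GG$ on $T$.  The group $D^\tm\tm GL_n(\Zp)$ acts on $\CM$, and
the two central copies of $\Zp^\tm$ act in the same way, up to inversion.
Let $z_1,\ldots,z_n$ be the basis dual to $e_1,\ldots,e_n$, and let $\CZ_j$
be the $\Qp$-span of $z_1,\ldots,z_j$.  Drinfeld's space $\Om_n$ is the
locus in $\mathbb{P}^{n-1}$ where no nonzero element of $\CZ_n$ vanishes.
The Hodge--Tate period map makes $\CM$ a $GL_n(\Zp)$-equivariant
pro-\'etale $D^\tm$-torsor over $\Om_{n,\Qq}$.  Over $\Cp$, after choosing a
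generator of $\Zp(1)$, the Hodge and Hodge--Tate filtrations give
equivariant exact sequences of vector bundles
\begin{equation}\label{eq-hodge}
 0\to\omega\to V\ot\OO\to\mathcal{L}\to 0,\qquad
 0\to\mathcal{L}\to\Zp^n\ot\OO\to\omega\to 0.
\end{equation}
Here $\mathcal{L}$ is the Lie algebra of $\GG$, and $\omega$ is the bundle of
invariant differentials on the Cartier dual.

Let $\Theta$ be the $\Zp$-span of $e_2,\ldots,e_n$, and let $Q$ be its
stabiliser in $GL_n(\Zp)$.  The next result shows that if we keep only the
action of $Q$, then the tilt of $\CM$ maps to the ordinary locus in
characteristic $p$.  The calculation of the ring $B$ in the proof follows
Weinstein~\cite{we}.

\begin{proposition}\label{prop-theta}
 For each affinoid perfectoid space $T$ over $\CM$ there is a natural
 continuous ring map $\theta\colon E_0/p\to\OO^\flat(T)$.  This construction is
 $D^\tm$-equivariant and $Q$-invariant, and $\theta_*\GG$ is ordinary.
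\end{proposition}
\begin{proof}
 Let $\mxi$ be the maximal ideal of $E_0$, and choose a coordinate $y$ on
 $\GG$ with $[p](y)=y^q\pmod{\mxi}$.  Let $A_r$ be the $E_0$-algebra that
 classifies Drinfeld structures of level $p^r$.  It is a regular local ring,
 finite over $E_0$, and the coordinates $y_{1,r},\ldots,y_{n,r}$ of the basis
 points form a regular system of parameters~\cite{dr}.  Over $A_1$, the
 series $[p](y)$ is a unit times a product of $q$ linear factors, one for
 each $p$-torsion point.  Comparing coefficients, we see that $p$ is
 divisible by $y_{1,1}$ and that $\mxi$ maps into the square of the maximal
 ideal of $A_1$.  In particular, we have
 \[ B_r:=A_r/(y_{1,r})=\Fq\psb{y_{2,r},\ldots,y_{n,r}}. \]
 The maps $B_r\to B_{r+1}$ are finite maps of regular local rings of the same
 dimension, so they are flat.  Let $\nxi$ be the maximal ideal of $B_1$, and
 let $B$ be the $\nxi$-adic completion of the union of the $B_r$.

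 We have $y_{j,r+1}^q=y_{j,r}\pmod{\mxi}$, so we can define
 $x_j^{1/q^r}=\lim_ky_{j,r+k}^{q^k}\in B$.  These elements give a map
 \[ \Fq\psb{x_2^{1/p^\infty},\ldots,x_n^{1/p^\infty}}\to B, \]
 which we claim is an isomorphism.  As $\mxi B_1\subseteq\nxi^2$, Nakayama's
 lemma shows that $\nxi B_r$ is generated by the elements
 $y_{j,r}^{q^{r-1}}$.  Our map therefore identifies the quotient of the
 source by $(x_2^{1/q},\ldots,x_n^{1/q})$ with $B/\nxi B$.  It also sends
 $x_j^{1/q}$ to $y_{j,1}$ modulo $\nxi^2$.  By flatness, the graded ring
 $\operatorname{gr}_{\nxi}B$ is polynomial over $B/\nxi B$ on the $y_{j,1}$.
 Our map is thus an isomorphism on associated graded rings, and the claim
 follows by completeness.

 Write $\widetilde{\GG}=\lim_p\GG$ for the universal cover.  It is unchanged
 by reduction modulo an ideal of definition containing $\mxi$, and so is
 identified with $\widetilde{\GG}_0$.  The $x_j$ are the coordinates in
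 $\widetilde{\GG}_0$ of the tautological elements $e_2,\ldots,e_n$ of the Tate
 module over $B$.  We have therefore shown that $B$ represents
 $\Hom(\Theta,\widetilde{\GG}_0)$ on adic $\Fq$-algebras.  This identification
 respects the actions of $D^\tm\tm\Aut(\Theta)$, and $\Aut(\Theta)$ fixes
 the image of $E_0/p$ in $B$.

 Now consider $T\to\CM$.  If $\varpi$ is a pseudo-uniformiser of $\OO^+(T)$
 that divides $p$ and the $u_i$, we have
 \[ \widetilde{\GG}(\OO^+(T))=\widetilde{\GG}_0(\OO^+(T)/\varpi)
    =\widetilde{\GG}_0(\OO^{\flat+}(T)). \]
 The elements $e_2,\ldots,e_n$ thus give a continuous map
 $B\to\OO^{\flat+}(T)$, and we let $\theta$ be its restriction to $E_0/p$.
 The group $Q$ acts on $B$ through $\Aut(\Theta)$, which gives the stated
 equivariance.  At any geometric point of $T$, the elements
 $e_2,\ldots,e_n$ are linearly independent in $\widetilde{\GG}_0$, and by
 construction they lie in the Tate module of $\theta_*\GG$.  The \'etale part
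 of $\theta_*\GG$ therefore has height $n-1$ at that point.  It follows that
 $\theta(u_1)$ vanishes nowhere, so it is invertible, and $\theta_*\GG$ is
 ordinary.
\end{proof}

Our next task is to understand the cohomology of $\Om_n$.  For $0<i<n$,
consider the profinite set of flags $F_1<\cdots<F_i<\CZ_n$ with
$\dim F_k=k$.  Call a locally constant $\Fp$-valued function on this set
\emph{degenerate} if it is a sum of functions, each of which is independent
of some $F_k$.  Let $\Sp_i(n)$ be the group of locally constant functions
modulo degenerate ones.  We also put $\Sp_0(n)=\Fp$, and $\Sp_i(n)=0$ for
$i\geq n$.  Each ordering of a linearly independent set
$\{w_0,\ldots,w_i\}\subset\CZ_n$ gives a flag, in which $F_k$ is spanned by
the first $k$ vectors.  The alternating sum of the evaluations at these flags
kills degenerate functions, so it defines an element
$\delta(w_0,\ldots,w_i)$ of the dual space $\Sp_i(n)^*$.

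\begin{theorem}[Colmez--Dospinescu--Nizio\l]\label{thm-cdn}
 There is a topological isomorphism
 $\Sp_i(n)^*\simeq H^i_{\mathrm{\acute{e}t}}(\Om_{n,\Cp};\Fp(i))$.  It is
 equivariant for $GL_n(\Qp)$ and for the Galois group of $\Qp$, which acts
 trivially on the source.  Up to sign, it sends $\delta(w_0,\ldots,w_i)$ to
 the product of the Kummer classes of $w_1/w_0,\ldots,w_i/w_0$.
\end{theorem}
\begin{proof}
 See~\cite[Theorem 1.1]{cdn}; the isomorphism is constructed there by
 integrating these symbols.
\end{proof}

Fix $m$ and $G$ as in Theorem~\ref{thm-detect}, and put $h=n-m$.  We let
$G$ fix $z_1,\ldots,z_h$ and act on the span of $z_{h+1},\ldots,z_n$ in the
given way.  For $j>h$, let $N_j\simeq\Z^h$ be the group of automorphisms that
add an integer combination of $z_1,\ldots,z_h$ to $z_j$ and fix the other
$z_i$.  Put $N=\prod_jN_j$ and $P=N\rtimes G$.  We regard $P$ as a discrete
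group.  It fixes $z_1$, so it is contained in $Q$, and the projection
$\Om_n\to\Om_h$ is $P$-invariant.  Let $\Sp_i(n,h)$ be the kernel of the
restriction map $\Sp_i(n)\to\Sp_i(h)$.

\begin{lemma}\label{lem-bruhat}
 The elements $\delta(w_0,\ldots,w_i)$ span a dense subspace of $\Sp_i(n)^*$,
 and the restriction map is surjective.  Moreover, $\Sp_i(n,h)$ has a finite
 $N$-invariant filtration whose quotients are groups $C_c(O,\Fp)$ of compactly
 supported locally constant functions.  Here each $O$ is a Schubert cell on
 which the closure $\Zp^h$ of one of the groups $N_j$ acts freely.
\end{lemma}
\begin{proof}
 This comes from the Bruhat filtration of Schneider and
 Stuhler~\cite[Section 4]{ss}, which we recall.  We may assume that $0<i<n$.
 The \emph{leading index} of a nonzero vector is the largest $j$ for which
 $z_j$ occurs in it.  A flag lies in the cell $(j_1,\ldots,j_i)$ if, for each
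 $k$, the leading indices of the nonzero vectors in $F_k$ are
 $j_1,\ldots,j_k$.  Let $j_{i+1}$ be the least index not in the list, and call
 the cell \emph{descending} if $j_1>\cdots>j_{i+1}$, in which case
 $j_{i+1}=1$.  Order the cells so that every initial segment has closed union,
 starting with the cells of flags contained in $\CZ_h$.  Filter the functions
 by their vanishing on initial segments.  The quotients are the groups
 $C_c(O,\Fp)$, and we claim that in $\Sp_i(n)$ the quotient is unchanged if
 $O$ is descending, and becomes zero otherwise.

 Suppose that $j_k<j_{k+1}$.  Forgetting $F_k$ then maps $O$ homeomorphically
 to a cell of partial flags.  The other cells over this one have $O$ in their
 closure, so they come later.  Any element of $C_c(O,\Fp)$ therefore extends
 to a function that is independent of $F_k$ and vanishes on all earlier
 cells.  Now suppose that $O$ is descending.  Given a flag in $O$, choose an
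 adapted basis $w_0,\ldots,w_{i-1}$ with leading indices $j_1,\ldots,j_i$, and
 put $w_i=z_1$.  All the other flags occurring in $\delta(w_0,\ldots,w_i)$ lie
 in the boundary of $O$.  Thus, on functions that vanish on the earlier cells,
 $\delta(w_0,\ldots,w_i)$ is evaluation at the given flag.  If such a function
 is degenerate, it must therefore vanish on $O$.  This proves the claim, and
 also shows that the functionals $\delta$ have no common kernel.

 Applying the claim to both $n$ and $h$, we see that restriction is surjective,
 and that its kernel is built from the descending cells with $j_1>h$.  (If
 $i\geq h$ then all descending cells have this property.)  On such a cell, the
 closure of $N_{j_1}$ already acts freely on the line $F_1$.
\end{proof}

We can now prove an analogue of Strickland's observation.

\begin{proposition}\label{prop-depth}
 We have $H^a(P;\Sp_i(n,h)^*)=0$ for all $a<h$.
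\end{proposition}
\begin{proof}
 Consider a cell $O$ as in the lemma.  It is a disjoint union of compact open
 $\Zp^h$-invariant sets, and each of these is a trivial torsor over its
 quotient.  Thus $C_c(O,\Fp)$ is a direct sum of copies of $C(\Zp^h,\Fp)$, and
 its dual is a product of copies of the completed group ring
 $\Fp\psb{\Zp^h}=\Fp\psb{t_1,\ldots,t_h}$.  The cohomology of $N_j=\Z^h$ with
 coefficients in this ring is computed by the Koszul complex on the regular
 sequence $t_1,\ldots,t_h$, so it is concentrated in degree $h$.  The
 Hochschild--Serre spectral sequence for $N_j\lhd N$ now gives
 $H^a(N;C_c(O,\Fp)^*)=0$ for $a<h$.  By the lemma, the same holds with
 coefficients in $\Sp_i(n,h)^*$.  We finish with the spectral sequence for
 $N\lhd P$.
\end{proof}

We now bring spectra back into the picture.

\begin{definition}
 Let $\CC$ be the category whose objects are the split perfectoid spaces $T$
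 over $\Om_{n,\Qq}$.  A morphism is an element $\gamma\in P$ together with a
 map $T\to T'$ covering the action of $\gamma$.  Define $\oCC$ in the same way
 over $\Cp$.  For a presheaf of spectra $\mathcal{F}$ on $\CC$, we write
 $\mathcal{F}(\CC)$ for its limit, and similarly for other categories.  A
 spectrum $M$ gives two presheaves
 \[ \un{M}(T)=M^{\pi_0T},\qquad M^\flat(T)=M_{\OO^\flat(T)}, \]
 and a map $\un{M}\to M^\flat$.
\end{definition}

For $T\in\CC$ we put $\tT=T\tm_{\Om_n}\CM$.  This is a $D^\tm$-torsor over $T$,
which has a section because $T$ is split.  Applying $\pi_0$ and extending the
structure group, we get a functor $\CC\to\CT$.  There are also evident functors
$\oCC\to\CC$ and $\oCC\to BP$.  For $p$-complete $M$, these give maps
\[ M^{B\Gm}\to\un{M}(\CC)\to\un{M}(\oCC)\leftarrow M^{BP}. \]
Split spaces form a basis for the pro-\'etale topology and have no higher
cohomology, so when $M=H\Fp$ the spectrum $\un{M}(\oCC)$ is
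$R\Gamma(P;R\Gamma_{\mathrm{\acute{e}t}}(\Om_{n,\Cp};\Fp))$; see~\cite[Sections
7, 14 and 15]{sc}.

In the next two results, $M$ is a spectrum whose homotopy groups are finite
$p$-groups, with $\pi_tM=0$ for $t>h$.  Only finitely many Postnikov layers of
$M$ contribute to any given homotopy group of $\un{M}(\oCC)$, and each layer is a
finite extension of copies of $\Sg^tH\Fp$.  Each such homotopy group therefore has
a natural finite filtration by subquotients of the groups
$H^a(P;H^i_{\mathrm{\acute{e}t}}(\Om_{n,\Cp};\Fp))$.

\begin{corollary}\label{cor-inject}
 The map $\pi_{-1}M^{BP}\to\pi_{-1}\un{M}(\oCC)$ is injective.
\end{corollary}
\begin{proof}
 Define $\oCC_h$ like $\oCC$, using $\Om_h$ with the trivial action of $P$.  Our
 map factors through $\un{M}(\oCC_h)$, and any $\Cp$-point of $\Om_h$ gives a
 retraction of $M^{BP}\to\un{M}(\oCC_h)$.  It will therefore suffice to show that
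 the cofibre of $\un{M}(\oCC_h)\to\un{M}(\oCC)$ has $\pi_0=0$.

 The projection $\Om_n\to\Om_h$ preserves symbols, and these are dense.  By
 Theorem~\ref{thm-cdn}, the induced map in cohomology is thus dual (up to sign)
 to the restriction $\Sp_i(n)\to\Sp_i(h)$.  It is injective, with cokernel
 $\Sp_i(n,h)^*$, and it is bijective for $i=0$.  It follows that $\pi_0$ of the
 cofibre is built from subquotients of the groups $H^a(P;\Sp_i(n,h)^*)$ with
 $i\geq 1$ and $a+i\leq h$.  These are zero by Proposition~\ref{prop-depth}.
\end{proof}

\begin{lemma}\label{lem-as}
 If an element $x\in\pi_{-1}\un{M}(\CC)$ maps to zero in
 $\pi_{-1}M^\flat(\CC)$, then it maps to zero in $\pi_{-1}\un{M}(\oCC)$.
\end{lemma}
\begin{proof}
 Let $\varphi$ denote the Frobenius map.  For split $T$, the map $\varphi-1$ on
 $\OO^\flat(T)$ is surjective, with kernel $C(\pi_0T,\Fp)$.  We thus have a
 natural cofibration
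 \[ \un{M}\to M^\flat\xra{\varphi-1}M^\flat\xra{\beta}\Sg\un{M}. \]
 By hypothesis $x=\beta(y)$ for some $y\in\pi_0M^\flat(\CC)$.  Let $\bar{x}$ and
 $\bar{y}$ be the restrictions of $x$ and $y$ to $\oCC$.  The Galois group of
 $\Qq$ acts on $\oCC$ over $\CC$, so it fixes $\bar{y}$.  Moreover,
 $\pi_0M^\flat(\oCC)$ is a module over $W(\overline{\mathbb{F}}_p)$, on which the
 Galois action is semilinear.

 Choose a Galois element $\sigma$ that fixes $\mu_p$ and acts on
 $\overline{\mathbb{F}}_p$ by the $q$'th power map.  By Theorem~\ref{thm-cdn} it
 acts trivially on $H^*_{\mathrm{\acute{e}t}}(\Om_{n,\Cp};\Fp)$.  Our finite
 filtration then shows that some power $(\sigma-1)^k$ annihilates
 $\pi_{-1}\un{M}(\oCC)$.  On the other hand, $\sigma-1$ is surjective on
 $W(\overline{\mathbb{F}}_p)$, so we can choose $c$ in that ring with
 $(\sigma-1)^kc=1$.  This gives
 \[ \bar{x}=\beta(\bar{y})=\beta((\sigma-1)^k(c\bar{y}))
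    =(\sigma-1)^k\beta(c\bar{y})=0. \qedhere \]
\end{proof}

\begin{lemma}\label{lem-compare}
 The classes $f(V)\in\pi_0ku^{B\Gm}$ and $f(\Q^n)\in ku^0BP$ have the same image
 in $\pi_0\un{ku}(\oCC)$.
\end{lemma}
\begin{proof}
 The sequences~\eqref{eq-hodge} descend along the torsors $\tT\to T$, giving
 exact sequences of vector bundles on $\oCC$ (that is, of compatible systems of
 finitely generated projective $\OO(T)$-modules).  The middle terms are the
 bundles associated to the representations $V$ of $\Gm$ and $\Q^n$ of $P$.  The
 $a$'th exterior power of either bundle is an extension whose two pieces are
 $\Lm^a\omega$ and $\mathcal{L}\ot\Lm^{a-1}\omega$.  These exterior powers
 therefore have the same class in the $K$-theory of the exact category of
 vector bundles on $\oCC$.  That spectrum maps to $\lim_TK(\OO(T))^\wedge_p$,
 which is $\un{ku}(\oCC)$ by Lemma~\ref{lem-rigid}.  The claim follows because
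 all our maps on $ku$-cohomology are ring maps.
\end{proof}

\begin{proposition}\label{prop-vanish}
 If $X_f\simeq\hS$, then $\partial\xi_f\in\pi_{-1}J^{B\Gm}$ maps to zero in
 $\pi_{-1}J^\flat(\CC)$.
\end{proposition}
\begin{proof}
 For $T\in\CC$, let $\tT_\bullet$ be the \v{C}ech nerve of $\tT\to T$, so that
 $\tT_j=\tT\tm(D^\tm)^j$.  Proposition~\ref{prop-theta} gives an ordinary
 $D^\tm$-equivariant $p$-divisible group $\theta_*\GG$ over $\OO^\flat(\tT)$.  As
 the torsor has a section, this descends to a group $\GG_T$ over $\OO^\flat(T)$.
 Put $\CE(T)=\CE(\OO^\flat(T),\GG_T)$, and define $\CE(\tT_j)$ similarly, using the
 pullback of $\GG_T$.  The existence of a section also shows that
 $\Tot\CE(\tT_\bullet)=\CE(T)$, and likewise for $\un{J}$.

 Restriction to $D^\tm$, followed by $\theta$, gives a map of cosimplicial pairs
 \[ (C(\Gm^\bullet,E_0/p),\GG)\to(\OO^\flat(\tT_\bullet),\GG_T). \]
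 Let $\Z$ act on $\tT$ through the scalar matrix $g\in GL_n(\Zp)$; this covers the
 identity on $T$.  Both $P$ and $g$ lie in $Q$, so the above map is natural on
 $\CC\tm B\Z$, with the source regarded as a constant functor.  By
 Proposition~\ref{prop-lift}, it lifts uniquely to a natural map of
 cosimplicial oriented pairs.  This gives a natural square of cosimplicial
 $E_\infty$ rings
 \[ \begin{CD}
   S^{\Gm^\bullet} @>>> E^\bullet \\
   @VVV @VVV \\
   \un{S}(\tT_\bullet) @>>> \CE(\tT_\bullet),
 \end{CD} \]
 which commutes because maps out of spherical Witt vectors are determined on
 $\pi_0/p$.  Apply $\Sg gl_1$ to the square, apply the logarithm to the bottom
 row, and take limits over the cosimplicial direction and over $\CC\tm B\Z$.
 Lemmas~\ref{lem-exotic} and~\ref{lem-log} show that $\partial\xi_f$ is killed by
 the composite
 \begin{equation}\label{eq-composite}
  J^{B\Gm}\to\un{J}(\CC\tm B\Z)\to\CE(\CC\tm B\Z).
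 \end{equation}

 To identify the target, recall that the scalar matrix $g$ acts on $\tT$ in the
 same way as the central element $g^{\pm 1}\in D^\tm$.  It therefore acts on
 $\GG_T$ as multiplication by $g$ or $g^{-1}$.  The connected part of $\GG_T$ is
 isomorphic to $\mu_{p^\infty}$, because finite \'etale covers of $T$ have
 sections.  Thus $\CE(T)\simeq KU_{\OO^\flat(T)}$, with the generator of $\Z$ acting
 as $\psi^{\pm 1}$.  It follows that the natural map
 $J^\flat(T)\to\CE(T)^{h\Z}$ is an equivalence, so that
 $\CE(\CC\tm B\Z)=J^\flat(\CC)$.  Under this identification, the composite
 \[ \un{J}(\CC)\to\un{J}(\CC\tm B\Z)\to\CE(\CC\tm B\Z) \]
 is induced by the usual map $\un{J}\to J^\flat$.

 It remains to check that the image of $\partial\xi_f$ in $\un{J}(\CC\tm B\Z)$ is
 the pullback of its image in $\un{J}(\CC)$.  The first map
 in~\eqref{eq-composite} comes from a composite functor
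 $\CC\tm B\Z\to\CT\tm B\Z\to\CT$, where the generator of $\Z$ acts on each torsor
 by the central element $g^{\pm 1}$.  This element acts on $V$ as a scalar.  The
 pullback of $\Lm^aV$ to $\CT\tm B\Z$ is therefore the tensor product of $\Lm^aV$
 with a line bundle on $B\Z$.  That line bundle has class $1$ in
 $ku^0B\Z=\Zp$.  Thus $f(V)$ has the same pullback along $\CT\tm B\Z\to\CT$ as
 along the projection, and the same follows for $\partial\xi_f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-detect}]
 Suppose that $X_f\simeq\hS$, and put $M=\tau_{\leq h}(J/p^r)$ for some $r\geq 1$.
 By Proposition~\ref{prop-vanish} and Lemma~\ref{lem-as}, the image of
 $\partial\xi_f$ in $\pi_{-1}\un{M}(\oCC)$ is zero.  By Lemma~\ref{lem-compare},
 this is also the image of $\partial f(\Q^n)\in J^1BP$.
 Corollary~\ref{cor-inject} now shows that $\partial f(\Q^n)$ vanishes in
 $M^1BP$.  The restriction of $\Q^n$ to $G$ is $U$ (which is self-dual), so
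 $\partial f(U)$ vanishes in $M^1Y$.  As $\dim Y\leq h+1$, the map
 $(J/p^r)^1Y\to M^1Y$ is injective.  Thus $\partial f(U)\in J^1Y$ is divisible by
 $p^r$ for every $r$.  The $\Zp$-module $J^1Y$ is finitely generated, so
 $\partial f(U)=0$, which means that $f(U)\in(\psi-1)KU^0Y$.
\end{proof}

To use this, we translate it into a statement about characters.  Let $C$ be a
cyclic $p$-group, with complex representation ring $R(C)$ and augmentation ideal
$\mathfrak{a}$.

\begin{corollary}\label{cor-functional}
 Suppose that $G=C^k$ in Theorem~\ref{thm-detect}, and that $2kl\leq n-m+1$.  Let
 $\mu_1,\ldots,\mu_k\colon R(C)\to\Z/p^r$ be additive maps that are invariant under
 $\Aut(C)$ and vanish on $\mathfrak{a}^{l+1}$.  If $X_f\simeq\hS$, then
 $\mu_1\ot\cdots\ot\mu_k$ vanishes on $f(U)\in R(C)^{\ot k}$.
\end{corollary}
\begin{proof}
 Let $Y_1$ be the $2l$-skeleton of the infinite lens space $BC$.  We have
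 $KU^0Y_1=\Zp\ot R(C)/\mathfrak{a}^{l+1}$ and $KU^1Y_1=0$, and $\psi$ acts through an
 automorphism of $C$.  By the universal coefficient theorem, each $\mu_i$ is a
 $\psi$-invariant element of $KU_0(Y_1;\Z/p^r)$.  As $p$ is odd, the Moore spectrum
 has a unital product, and we can form the external product of these elements in
 $KU_0(Y_1^k;\Z/p^r)$.  It is again $\psi$-invariant, so it annihilates
 $(\psi-1)KU^0(Y_1^k)$.  Now apply the theorem with $Y=Y_1^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
 As $\kappa_n$ is an abelian $p$-group, its finitely generated subgroups are
 finite.  Any quotient of a finite abelian group is isomorphic to a subgroup, so
 it will be enough to find suitable quotients of subgroups generated by finitely
 many $X_f$.

 For~(a), let $C$ have order $p$, and let $G=C^k$ act on
 $\Z[e^{2\pi i/p}]^k$, so that $m=k(p-1)$.  Put $l=r(p-1)$; our hypothesis then
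 says that $2kl\leq n-m+1$.  Let $\eta\in R(C)$ be the regular representation
 minus $p$, so its character is $0$ at the identity and $-p$ elsewhere.  Write
 $\eta_i\in R(G)$ for the copy of $\eta$ coming from the $i$'th factor.  The series
 \[ v=\frac{1}{p}\left(1-\frac{1-t^p}{(1-t)^p}\right)=-t+\cdots \]
 has integer coefficients, and $\Z\psb{t}=\Z\psb{v}$.  We can thus define elements
 $f_j\in I$ by
 \[ (1-t)^{-n}\Bigl(1+\sum_{a=1}^n(-t)^a\lambda_a\Bigr)=1+\sum_{j\geq 1}f_jv^j. \]
 Comparing characters, we find that the left hand side evaluates on $U$ to
 $\prod_i(1+\eta_iv)$.  Hence $f_j(U)$ is the $j$'th elementary symmetric function
 of $\eta_1,\ldots,\eta_k$.

 For $x\in R(C)$ with character $\chi$, put
 \[ \nu(x)=\frac{1}{p(1-p)}\sum_{\gamma\neq 1}(\chi(\gamma)-\chi(1)). \]
 The sum is an integer divisible by $p$, so $\nu$ gives an invariant map to
 $\Z/p^r$, with $\nu(1)=0$ and $\nu(\eta)=1$.  If $x\in\mathfrak{a}^{l+1}$ then the
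 sum is the trace of an element of $p^r(e^{2\pi i/p}-1)\Z[e^{2\pi i/p}]$, so it is
 divisible by $p^{r+1}$, and $\nu(x)=0$.  Now
 $\nu^{\ot j}\ot\dim^{\ot(k-j)}$ sends $f_j(U)$ to $1$, and sends $f_i(U)$ to $0$
 for $i\neq j$.  By Corollary~\ref{cor-functional}, any relation
 $\sum_{j=1}^kc_j[X_{f_j}]=0$ in $\kappa_n$ has all $c_j$ divisible by $p^r$.  The
 group generated by $X_{f_1},\ldots,X_{f_k}$ therefore maps onto $(\Z/p^r)^k$.

 For~(b), fix $s>2d$ and let $C$ have order $p^s$.  Given $t\geq 1$, put
 \[ k=st,\qquad m=kp^s,\qquad r=(2s+1)k+1,\qquad l=rp^s, \]
 and suppose that $2kl\leq n-m+1$.  Let $G=C^k$ act on the sum of the regular
 representations of its factors.  For $\gamma\in G$, let $x_a(\gamma)$ be the number
 of components of $\gamma$ that have order exactly $p^a$.  For $1\leq a\leq s$, let
 $y_a\in I$ be the polynomial that expresses $\psi^{p^a}-\psi^{p^{a-1}}$ in terms of
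 exterior powers.  The character of $y_a(U)$ is then $p^sx_a$.  For each nonzero
 multi-index $\alpha\in\{0,\ldots,t\}^s$, put
 \[ f_\alpha=\prod_{a=1}^s\ \prod_{0\leq b<\alpha_a}(y_a-bp^s)\in I. \]
 The character of $f_\alpha(U)$ is $d_\alpha\prod_a\binom{x_a}{\alpha_a}$, where the
 integer $d_\alpha=\prod_ap^{s\alpha_a}\alpha_a!$ has $p$-adic valuation at most
 $(s+1)k$.

 For $0\leq a\leq s$, let $\nu_a\colon R(C)\to\Z/p^r$ be given by summing the
 character over the elements of order $p^a$.  This is invariant.  It vanishes on
 $\mathfrak{a}^{l+1}$, because $(\zeta-1)^{p^s}$ is divisible by $p$ whenever
 $\zeta^{p^s}=1$.  Given another nonzero $\beta\in\{0,\ldots,t\}^s$, form a $k$-fold
 tensor product with $\beta_a$ factors equal to $\nu_a$ for each $a\geq 1$, and the
 remaining factors equal to $\nu_0$.  This sends $f_\alpha(U)$ to
 $d'_\beta d_\alpha\prod_a\binom{\beta_a}{\alpha_a}$, where
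 $d'_\beta=\prod_a(p^a-p^{a-1})^{\beta_a}$ has valuation at most $sk$.  By
 Corollary~\ref{cor-functional}, a relation $\sum_\alpha c_\alpha[X_{f_\alpha}]=0$
 implies that
 \[ \sum_\alpha c_\alpha d_\alpha\prod_a\binom{\beta_a}{\alpha_a}=0
    \pmod{p^{(s+1)k+1}} \]
 for all $\beta$.  The matrix of products of binomial coefficients is
 unitriangular, so each $c_\alpha d_\alpha$ is divisible by $p^{(s+1)k+1}$, and each
 $c_\alpha$ is divisible by $p$.  Thus $\kappa_n$ contains an elementary abelian
 group of rank $(t+1)^s-1$.  For fixed $p$ and $s$, the lower bound that we imposed
 on $n$ is quadratic in $t$.  For large $n$ we can therefore take $t$ to be at least
 a fixed positive multiple of $\sqrt{n}$, and the rank then exceeds $n^d$.
\end{proof}

\begin{remark}\label{rem-comparison}
 We end with some comments on how this relates to other constructions.  The
 $J$-construction of~\cite{bbghps} starts from real representations of finite
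 quotients of $\Gm$, and the dualising sphere of~\cite{bghs} is attached to the
 adjoint representation.  In~\cite{bghs,hls}, exotic spectra are recognised by
 restricting to finite subgroups of $\Gm$, which requires $p-1$ to divide $n$.  Our
 group $G$ instead acts on the \'etale part of $\GG$ over the ordinary locus, so
 there is no such condition.

 The lattice $N$ is what allows the range in Theorem~\ref{thm-detect} to grow.
 Without it, the classes in $H^1(\Om_n)$ could support differentials hitting
 $H^2(G)$, however large $n$ might be.  With it, they first contribute in total
 degree $n-m+1$.

 Finally, our results are only lower bounds.  They do not determine $\kappa_n$, and
 we do not claim that the constants in Theorem~\ref{thm-main} are sharp.  We have
 also not treated $p=2$, where the element $-1\in\Zp^\tm$ would have to be taken
 into account in Proposition~\ref{prop-vanish}.
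\end{remark}

\begin{thebibliography}{99}

\bibitem{bmr} T.~Barthel, L.~Mann, R.~Ray, T.~M. Schlank, A.~Senger,
 J.~Weinstein and X.~Zhou, \emph{On the chromatic splitting conjecture in
 coheight 1}, arXiv:2611.27879.

\bibitem{bssw:pic} T.~Barthel, T.~M. Schlank, N.~Stapleton and J.~Weinstein,
 \emph{On Hopkins' Picard group}, arXiv:2407.20958.

\bibitem{bssw:rat} T.~Barthel, T.~M. Schlank, N.~Stapleton and J.~Weinstein,
 \emph{On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.

\bibitem{bbghps} A.~Beaudry, I.~Bobkova, P.~G. Goerss, H.-W. Henn, V.-C. Pham and
 V.~Stojanoska, \emph{The exotic $K(2)$-local Picard group at the prime $2$},
 arXiv:2212.07858.

\bibitem{bghs} A.~Beaudry, P.~G. Goerss, M.~J. Hopkins and V.~Stojanoska,
 \emph{Dualizing spheres for compact $p$-adic analytic groups and duality in
 chromatic homotopy}, Invent. Math. 229 (2022).

\bibitem{blllsz} I.~Bobkova, A.~Lachmann, A.~Li, A.~Lima, V.~Stojanoska and
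 A.~Y. Zhang, \emph{Bounding the $K(p-1)$-local exotic Picard group at $p>3$},
 arXiv:2403.15572.

\bibitem{bo} A.~K. Bousfield, \emph{On the telescopic homotopy theory of spaces},
 Trans. Amer. Math. Soc. 353 (2001).

\bibitem{cl} D.~Clausen, \emph{$p$-adic $J$-homomorphisms and a product formula},
 arXiv:1110.5851.

\bibitem{cn} F.~R. Cohen and J.~A. Neisendorfer, \emph{Note on desuspending the
 Adams map}, Math. Proc. Cambridge Philos. Soc. 99 (1986).

\bibitem{cdn} P.~Colmez, G.~Dospinescu and W.~Nizio\l, \emph{Integral $p$-adic
 \'etale cohomology of Drinfeld symmetric spaces}, Duke Math. J. 170 (2021).

\bibitem{dr} V.~G. Drinfeld, \emph{Elliptic modules}, Mat. Sb. 94 (1974).

\bibitem{ga} O.~Gabber, \emph{$K$-theory of Henselian local rings and Henselian
 pairs}, Contemp. Math. 126 (1992).

\bibitem{ghmr} P.~Goerss, H.-W. Henn, M.~Mahowald and C.~Rezk, \emph{On Hopkins'
 Picard groups for the prime $3$ and chromatic level $2$}, J. Topol. 8 (2015).

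\bibitem{hls} D.~Heard, G.~Li and X.~D. Shi, \emph{Picard groups and duality for
 Real Morava $E$-theories}, arXiv:1810.05439.

\bibitem{hms} M.~J. Hopkins, M.~Mahowald and H.~Sadofsky, \emph{Constructions of
 elements in Picard groups}, Contemp. Math. 158 (1994).

\bibitem{lu} J.~Lurie, \emph{Elliptic cohomology II: orientations}, preprint, 2018.

\bibitem{ma} A.~Mathew, \emph{The Galois group of a stable homotopy theory},
 Adv. Math. 291 (2016).

\bibitem{re} C.~Rezk, \emph{The units of a ring spectrum and a logarithmic
 cohomology operation}, J. Amer. Math. Soc. 19 (2006).

\bibitem{ss} P.~Schneider and U.~Stuhler, \emph{The cohomology of $p$-adic
 symmetric spaces}, Invent. Math. 105 (1991).

\bibitem{sc} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem{sw} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups},
 Camb. J. Math. 1 (2013).

\bibitem{st} N.~P. Strickland, \emph{Gross--Hopkins duality}, Topology 39 (2000).

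\bibitem{su1} A.~A. Suslin, \emph{On the $K$-theory of algebraically closed
 fields}, Invent. Math. 73 (1983).

\bibitem{su2} A.~A. Suslin, \emph{On the $K$-theory of local fields}, J. Pure Appl.
 Algebra 34 (1984).

\bibitem{we} J.~Weinstein, \emph{Semistable models for modular curves of arbitrary
 level}, Invent. Math. 205 (2016).

\end{thebibliography}

\end{document}
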